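\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Ann}{ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\up}[1]{\lceil #1\rceil}

\begin{document}

\title[$F$-jumping coefficients in excellent rings]
{On test ideals and $F$-jumping coefficients in excellent rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

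\begin{abstract}
We prove discreteness and rationality of the $F$-jumping coefficients of every ideal in every excellent regular ring of characteristic $p>0$, and in every excellent normal domain of characteristic $p$ with finitely generated anti-canonical algebra. The proof also shows that every reduced excellent ring of characteristic $p$ has a completely stable big test element.
\end{abstract}

\maketitle

\section{Introduction}

Unless we say otherwise, a ring is a commutative Noetherian $\mathbb F_p$-algebra, and $q=p^e$, $q'=p^{e'}$.

The generalized test ideals $\tau(\fa^t)$ of Hara and Yoshida \cite{HY} decrease as $t$ grows, and the values of $t$ at which they drop are the \emph{$F$-jumping coefficients} of $\fa$. Blickle, Musta\c t\u a and Smith proved that these are rational and have no accumulation points for regular rings essentially of finite type over an $F$-finite field \cite{BMS1}, and for principal ideals of $F$-finite regular rings \cite{BMS2}. Katzman, Lyubeznik and Zhang \cite{KLZ} treated principal ideals of excellent regular local rings. They suggested that the result might hold for all ideals of all excellent regular rings. They also left open whether all such rings satisfy their condition (*), which is needed for their definition of $\tau(\fa^t)$.

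Much more is now known for $F$-finite rings. Following \cite{BSTZ} and \cite{STZ}, Schwede and Tucker \cite{ST} handled all ideals on $F$-finite normal pairs $(R,\Delta)$ with $K_R+\Delta$ $\mathbb Q$-Cartier. They asked in \cite[Section 6]{ST} about excellent $\mathbb Q$-Gorenstein local rings with a dualizing complex. Chiecchio, Enescu, Miller and Schwede \cite{CEMS} weakened the $\mathbb Q$-Cartier hypothesis to finite generation of the anti-canonical algebra of the pair, still for $F$-finite $R$. For varieties, discreteness alone survives a further weakening \cite{GS}, which we do not pursue. Ajit \cite{Aj} showed that rationality fails if no hypothesis is made on $K_R$.

Beyond the $F$-finite case, the first difficulty is the existence of a theory of test ideals. Hochster and Huneke \cite{HH} constructed test elements in reduced rings essentially of finite type over an excellent local ring. Sharp \cite{Sh} did so for reduced quotients of excellent regular rings whose Frobenius is intersection flat, and asked whether every excellent regular ring has this property. It is known for regular rings essentially of finite type over an excellent local ring and for several kinds of Tate algebras \cite{DEST,DGT}. For a general excellent regular ring, \cite{DEST} proves that Frobenius powers commute with intersections of radical ideals. Related openness theorems are in \cite{HoY}. (The preprint \cite{Ep} asserts intersection flatness for all \emph{locally} excellent regular rings; Section \ref{S:example} gives a counterexample to that assertion.)

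In this paper we remove $F$-finiteness from the theorems of \cite{ST} and \cite{CEMS}. Our main result, Theorem \ref{main}, is the following: \emph{if $R$ is an excellent normal domain with a canonical module, $\Delta\ge0$ is a $\mathbb Q$-divisor and $\bigoplus_{j\ge0}R(\lfloor -j(K_R+\Delta)\rfloor)$ is finitely generated, then the $F$-jumping coefficients of every nonzero ideal are rational and have no accumulation points.} The ring need not be local or of finite dimension. In particular the conclusion holds for every ideal of every excellent regular ring (Corollary \ref{mainreg}). On the way we show that excellent regular rings have intersection flat Frobenius, and so satisfy (*) (Theorem \ref{regular}). We also show that in every reduced quasi-excellent ring big test elements exist and big test ideals commute with localization and completion (Theorem \ref{test}). This answers the questions of \cite{KLZ}, \cite{ST} and \cite{Sh} mentioned above.

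The main new step is a passage to countable rings. We prove that the module of differentials of an excellent regular ring is Mittag-Leffler, so that a countable such ring is formally smooth over $\mathbb F_p$. It follows that a countable quasi-excellent ring has a faithfully flat regular extension which is a quotient of an excellent regular ring, and there a computation in the style of Fedder applies. Once test ideals are under control, we extend to arbitrary ideals the method of Frobenius actions on Artinian modules from \cite{KLZ}.

\section{Preliminaries: flat modules and order ideals}

We write $F^e_*M$ for the module $M$ with scalars restricted along the $e$-th Frobenius, and $F^e_*x$ for its elements. We write $R^\circ$ for the complement of the minimal primes, $k(\fp)$ for the residue field at $\fp$, and $\Omega_R=\Omega_{R/\mathbb F_p}$. A ring is \emph{quasi-excellent} if it is a G-ring and every algebra of finite type over it has closed singular locus. A ring map is \emph{regular} if it is flat with geometrically regular fibres. A map of modules is \emph{pure} if it stays injective after tensoring with any module.

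As in \cite{KLZ}, a ring satisfies \emph{condition} (*) if it is regular and, for each ideal $\fa$ and each $e$, there is a smallest ideal $I_e(\fa)$ with $\fa\subset I_e(\fa)^{[q]}$. In such a ring
\begin{equation}\label{unit}
I_e(d)=R\qquad\text{for } d\in R^\circ \text{ and } e\gg0 .
\end{equation}
Indeed, the ideals $I_e(d)$ ascend, and by Krull's intersection theorem their union lies in no maximal ideal.

A flat $A$-module $M$ is \emph{Mittag-Leffler} if for each $n$ and each $x\in A^n\otimes M$ there is a smallest submodule $G\subset A^n$ with $x\in G\otimes M$ \cite[Tag 059S]{St}. This is equivalent to intersection flatness \cite[Theorem 4.3.1]{DET}. We will use the following known results.

\begin{enumerate}
\item[(K1)] The Mittag-Leffler property descends along faithfully flat ring maps, and a countably generated flat Mittag-Leffler module is projective (\cite{RG}, \cite[Tags 05A5, 059X]{St}).
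\item[(K2)] If $A$ is regular, then $\Omega_A$ is flat. If moreover $\Omega_A$ is projective, then $A$ is formally smooth over $\mathbb F_p$ for the discrete topology. (By Popescu's theorem $A$ is a filtered colimit of smooth $\mathbb F_p$-algebras, so $\Omega_A$ is flat and $H_1(L_{A/\mathbb F_p})=0$; see \cite[Tags 07GC, 031J]{St}.)
\item[(K3)] If $S$ is a power series ring over a field and $g_1,\dots,g_r\in S$ are part of a regular system of parameters of $S_\fP$, there are derivations $D_1,\dots,D_r$ of $S$ with $\det(D_ig_j)\notin\fP$ (Nagata; \cite[Theorem 30.10]{Ma}).
\item[(K4)] If $R\to R'$ is regular, then $F^e_*R\otimes_RR'\to F^e_*R'$ is faithfully flat \cite{Ra,An}.
\item[(K5)] If $R$ is quasi-excellent, then the map from $R$ to any ideal-adic completion is regular \cite[Tag 0AH2]{St}, and $R[[X_1,\dots,X_n]]$ is quasi-excellent (Gabber; \cite{KS}).
\item[(K6)] If $R\to R'$ is regular and faithfully flat and $R'$ is a G-ring, then $R$ is a G-ring \cite[Theorem 32.2]{Ma}.
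\item[(K7)] Over a regular ring, base change along Frobenius takes injective modules to injective modules \cite[Proposition 1.5]{HS}.
\item[(K8)] Let $N$ be an Artinian module over a complete regular local ring, let $Q>1$ be a power of $p$, and let $\theta:N\to N$ be \emph{$Q$-linear}, that is, additive with $\theta(az)=a^Q\theta(z)$. Then the chain $\ker\theta^n$ stabilizes (Hartshorne--Speiser, Lyubeznik; \cite[Lemma 5.1]{KLZ}).
\end{enumerate}

The next lemma is standard.

\begin{lem}\label{flat}
Let $u:M\to M'$ be a map of flat $A$-modules.
\begin{enumerate}
\item[(a)] If $u\otimes k(\fp)$ is injective for every prime $\fp$, then $u$ is pure.
\item[(b)] Suppose that $(A,\fm)$ is local and $M\otimes N$ is $\fm$-adically separated for all finitely generated $N$. If $u\otimes k(\fm)$ is injective, then $u$ is pure.
\item[(c)] If $u$ is pure and $M'$ is a product $A^\Lambda$, then $M$ is Mittag-Leffler.
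\end{enumerate}
\end{lem}

\begin{proof}
By flatness, the class of modules $N$ for which $u\otimes N$ is injective is closed under extensions. In (a) it contains every $A/\fp$, since $M/\fp M\subset M\otimes k(\fp)$. In (b) it contains the modules of finite length, and then all finitely generated modules by separatedness. For (c), an element of $A^n\otimes M$ lies in $G\otimes M$ exactly when its image in $(A^n/G)\otimes A^\Lambda=(A^n/G)^\Lambda$ is zero. So the span of its coordinates in $(A^n)^\Lambda$ is the smallest such $G$.
\end{proof}

We need a version of $I_e$ for singular rings. It comes from extending the classical notion of order ideal to modules that are not finitely generated.

\begin{defi}
Let $M$ be an $R$-module and $x\in M$. An ideal $\fo$ is the \emph{order ideal} of $x$, written $\fo_M(x)$, if for every injective module $E$ and every $z\in E$,
\[
x\otimes z=0\text{ in }M\otimes E\iff \fo z=0 .
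\]
\end{defi}

If $(0:_EJ)\subset(0:_EJ')$ for all injective $E$, then $J'\subset J$, as one sees by embedding $R/J$ in an injective module. So the order ideal is unique if it exists.

\begin{lem}\label{order}
Let $x\in M$.
\begin{enumerate}
\item[(a)] If $M$ is finitely generated, then $\fo_M(x)$ exists and equals $\{\phi(x)\mid\phi\in\Hom(M,R)\}$. The same formula holds for any $M$ if $R$ is complete local and $\fo_M(x)$ exists.
\item[(b)] A pure map $M\to M'$ changes neither the existence nor the value of the order ideal of $x$.
\item[(c)] Let $R\to R'$ be flat. If $x$ has order ideal $\fo$, then $x\otimes1\in M\otimes R'$ has order ideal $\fo R'$. If $R'$ is faithfully flat and $x\otimes1$ has an order ideal, then so does $x$.
\end{enumerate}
\end{lem}

\begin{proof}
For finitely generated $M$ and injective $E$ we have $M\otimes E\cong\Hom(\Hom(M,R),E)$. If $R$ is complete local and $E$ is the injective hull of the residue field, then $\Hom(M\otimes E,E)\cong\Hom(M,R)$ for all $M$, and an ideal is determined by its annihilator in $E$. This gives (a), and (b) is clear.

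For (c), let $N$ run through the finitely generated submodules of $M$ containing $x$. The ideals $\fo_N(x)$ decrease as $N$ grows, and $x\otimes z$ vanishes in $M\otimes E$ if and only if it vanishes in some $N\otimes E$. Hence a least member of the family $\{\fo_N(x)\}$ is the order ideal of $x$ in $M$. Conversely, if $\fo=\fo_M(x)$ exists, then $\fo\subset\fo_N(x)$ for all $N$, and taking $z=1\in R/\fo\subset E$ yields an $N$ with equality. Now (c) follows, because the $N\otimes R'$ are cofinal among the finitely generated submodules of $M\otimes R'$, and $\fo_{N\otimes R'}(x\otimes1)=\fo_N(x)R'$ by (a).
\end{proof}

\section{A criterion for rationality and discreteness}

The result of this section is a variant of \cite[Theorem 3.1]{KLZ}, and the argument with a minimal invariant set is taken from there.

\begin{prop}\label{criterion}
Let $Q\ge2$ and $m\ge1$ be integers and let $\cJ\subset(0,\infty)$. Assume that
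\begin{enumerate}
\item[(a)] for every $t\ge0$ there is $\epsilon>0$ with $\cJ\cap(t,t+\epsilon)=\emptyset$;
\item[(b)] $Q\cJ\subset\cJ$;
\item[(c)] if $t\in\cJ$ and $t>m+1$, then $t-1\in\cJ$;
\item[(d)] no rational $\gamma\ge m+1$ with denominator prime to $Q$ is an accumulation point of $\cJ$.
\end{enumerate}
Then $\cJ\subset\mathbb Q$, and $\cJ$ has no accumulation point in $\mathbb R$.
\end{prop}

\begin{proof}
The accumulation points of $\cJ$ are positive by (a) and stable under multiplication by $Q$ by (b). So by (d) none of them is rational. Let $X$ be the image of $\cJ\cap(m,m+1]$ in $\mathbb R/\mathbb Z$. By (b) and (c), $QX\subset X$.

Suppose that $X$ is infinite. Its set $X'$ of accumulation points is nonempty, closed and $Q$-stable, and contains no point of $\mathbb Q/\mathbb Z$. By compactness and Zorn's lemma, $X'$ contains a minimal nonempty closed $Q$-stable set $Y$. By (a), each point of the circle has an open arc immediately to its right which misses $Y$. Thus the complement of $Y$ is nonempty, and the right endpoint of any of its components is isolated in $Y$. The accumulation points of $Y$ therefore form a proper closed $Q$-stable subset, which must be empty. So $Y$ is finite. But a finite $Q$-stable set lies in $\mathbb Q/\mathbb Z$, a contradiction.

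Hence $X$ is finite and lies in $\mathbb Q/\mathbb Z$. By (c) the conclusion holds for $\cJ\cap(m,\infty)$, and then by (a) and (b) it holds for $\cJ$.
\end{proof}

\section{Excellent regular rings}

This section is devoted to the following theorem.

\begin{thm}\label{regular}
If $A$ is an excellent regular ring, then the flat modules $\Omega_A$ and $F^e_*A$ are Mittag-Leffler. In particular, $A$ satisfies condition {\rm(*)}.
\end{thm}

For local $A$ the assertion about $F^e_*A$ is in \cite{DEST}, and the idea of globalizing through openness of pure loci is from \cite{DET}. We obtain the required openness from the regular loci of purely inseparable covers.

Recall that for a local $\mathbb F_p$-algebra $(C,\fn,L)$ the sequence
\begin{equation}\label{conormal}
0\to\fn/\fn^2\to\Omega_C\otimes L\to\Omega_L\to0
\end{equation}
is exact, because $L$ is separable over $\mathbb F_p$. We call elements of a module $M$ \emph{independent at $\fp$} if they are linearly independent in $M\otimes k(\fp)$.

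\begin{lem}\label{cover}
Let $A$ be regular, $\fp\in\Spec A$, $e\ge1$ and $f_1,\dots,f_r\in A$. Let $\fP$ be the unique prime over $\fp$ of
\[
B=A[Y_1,\dots,Y_r]/(Y_1^q-f_1,\dots,Y_r^q-f_r).
\]
\begin{enumerate}
\item[(a)] The elements $df_j\in\Omega_A$ are independent at $\fp$ if and only if $B_\fP$ is regular.
\item[(b)] In that case the monomials $F^e_*f^\alpha\in F^e_*A$, $0\le\alpha_j<q$, are independent at $\fp$.
\item[(c)] There is a family $(f_\lambda)$ in $A$ whose differentials form a basis of $\Omega_A\otimes k(\fp)$ and whose monomials with exponents less than $q$ form a basis of $F^e_*A\otimes k(\fp)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $(C,\fn,L)$ be the localization of $A[Y]$ at the preimage of $\fP$. Since $\dim B_\fP=\dim C-r$, the ring $B_\fP$ is regular exactly when the $Y_j^q-f_j$ are independent in $\fn/\fn^2$. Their differentials are the $-df_j$, and $\Omega_A\otimes L$ is a direct summand of $\Omega_C\otimes L$. Now apply \eqref{conormal}.

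(b) The map $B_\fP=B\otimes A_\fp\to F^e_*A_\fp$, $Y_j\mapsto F^e_*f_j$, is a local map of regular local rings of equal dimension with zero-dimensional closed fibre. It is therefore faithfully flat \cite[Theorem 23.1]{Ma}, and so it stays injective after tensoring over $A$ with $k(\fp)$.

(c) Take elements of $A$ forming a regular system of parameters of $A_\fp$, together with elements of $A$ whose images form a $p$-basis of $k(\fp)$. The latter exist because the differentials of elements of $A$ span $\Omega_{k(\fp)}$. The first assertion follows from \eqref{conormal}. The $k(\fp)$-subalgebra of $F^e_*(A_\fp/\fp^{[q]}A_\fp)$ generated by the $F^e_*f_\lambda$ maps onto the residue field and contains generators of the nilpotent maximal ideal, so it is the whole ring. Hence the monomials span, and they are independent by (b).
\end{proof}

\begin{lem}\label{complete}
Let $S=k[[x_1,\dots,x_n]]$ with $k$ a field. Then $F^e_*S$ and $\Omega_S$ admit pure maps to products of copies of $S$.
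\end{lem}

\begin{proof}
Such products are flat, since $S$ is Noetherian. Let $\fm$ be the maximal ideal and let $(b_\mu)$ be a basis of $k$ over $k^q$. Each $s\in S$ is uniquely a convergent sum $\sum s_{\mu,\alpha}^q\,b_\mu x^\alpha$ with $0\le\alpha_i<q$. The map $F^e_*s\mapsto(s_{\mu,\alpha})$ is $S$-linear and injective modulo $\fm$. For finitely generated $N$, the module $F^e_*S\otimes N$ is finitely generated over the local ring $F^e_*S$, hence $\fm$-adically separated. So Lemma \ref{flat}(b) applies.

For $\Omega_S$ it suffices, by Lemma \ref{flat}(a), to show that the derivations $S\to S$ separate the elements of $\Omega_S\otimes k(\fp)$ for each prime $\fp$. For $\fp=\fm$ use \eqref{conormal}, the $\partial/\partial x_i$, and the derivations of $k$ applied to coefficients.

If $\fp\ne\fm$, choose $x\in\fm\setminus\fp$. The identity $x\,df=d(xf)-f\,dx$ shows that $\Omega_S\otimes k(\fp)$ is spanned by differentials of elements of $\fm$. So let $f_1,\dots,f_r\in\fm$ have differentials independent at $\fp$. We must show that the vectors $(Df_1,\dots,Df_r)$, with $D$ a derivation of $S$, span $k(\fp)^r$. The ring
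\[
B=S[Y]/(Y_j^p-f_j)_j=S[[Y]]/(Y_j^p-f_j)_j
\]
is regular at the prime $\fP$ over $\fp$, by Lemma \ref{cover}. Hence the regular sequence $Y_j^p-f_j$ is part of a regular system of parameters at the corresponding prime of $S[[Y]]$. By (K3) there are derivations $D_i$ of $S[[Y]]$ with $\det(D_if_j)\ne0$ in $k(\fP)$. Since $B$ is $S$-free on finitely many monomials $Y^\alpha$, the derivation $S\to B$ induced by $D_i$ equals $\sum_\alpha Y^\alpha D_{i\alpha}$ for derivations $D_{i\alpha}$ of $S$. The vectors $(D_{i\alpha}f_j)_j$ then span $k(\fP)^r$, and hence $k(\fp)^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Let $M=M(A)$ be $\Omega_A$ or $F^e_*A$, with $e\ge1$. If $df_1,\dots,df_r$ are independent at $\fp$, we call the family of the $df_j$, respectively of the monomials $F^e_*f^\alpha$, \emph{standard at $\fp$}. By Lemma \ref{cover}, a standard family is independent at $\fp$, and each finite subset of $M\otimes k(\fp)$ lies in the span of one.

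Suppose first that $A$ is local. For $B$ as in Lemma \ref{cover}, the map $B\to B\otimes\hat A$ is regular. So a family standard at $\fp$ maps to a family in $M(\hat A)$ standard at every prime over $\fp$. Therefore $M\otimes\hat A\to M(\hat A)$ is injective on all fibres, hence pure. By Lemmas \ref{complete} and \ref{flat}(c), $M\otimes\hat A$ is Mittag-Leffler, and by (K1) so is $M$.

Now let $A$ be arbitrary. We claim that the set $U$ of primes at which given elements $w_1,\dots,w_r\in M$ are independent is open. It is stable under generization by Lemma \ref{flat}(b). For $\fp\in U$ there are $s\notin\fp$ and a family $(w'_j)$ standard at $\fp$ such that
\[
sw_i\equiv\sum_ja_{ij}w'_j\pmod{\fp M},
\]
where the matrix $(a_{ij})$ over $A$ has an $r\times r$ minor outside $\fp$. The regular locus of $B$ is open and $\Spec B\to\Spec A$ is a homeomorphism, so $(w'_j)$ is standard on a neighbourhood of $\fp$. Thus $U$ contains a nonempty open subset of $V(\fp)$. By Nagata's topological criterion \cite[Theorem 24.2]{Ma}, $U$ is open.

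Let $x\in A^n\otimes M$ and fix $\fp$. By the local case there is a smallest $G\subset A_\fp^n$ with $x\in G\otimes M_\fp$. Write $x=\sum_{i=1}^rv_i\otimes w_i$, where the $v_i$ minimally generate $G$. The $w_i$ are independent at $\fp$. Otherwise we would have, say, $w_1\in\sum_{i>1}a_iw_i+\fp M_\fp$, and $G$ could be replaced by its proper submodule $\fp G+\sum_{i>1}A_\fp(v_i+a_iv_1)$.

By the claim and Lemma \ref{flat}(a), there is $s\notin\fp$ such that this expression for $x$ holds over $A_s$ and the $w_i$ define a pure map $A_s^r\to M_s$. Tensoring this map with $A_s^n/G'$ shows that $x\in G'\otimes M_s$ if and only if $G'$ contains every $v_i$. The same is true over each localization of $A_s$. So smallest submodules exist on an open cover of $\Spec A$ and agree on overlaps. They glue to the required submodule of $A^n$.

Finally, $J\cdot F^e_*A=F^e_*J^{[q]}$ for an ideal $J$. So the case $n=1$ gives $I_e(f)$ for every $f\in A$, and $I_e(\fa)=\sum_{f\in\fa}I_e(f)$.
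\end{proof}

With (K1) and (K2) we obtain the following.

\begin{cor}\label{smooth}
A countable excellent regular ring is formally smooth over $\mathbb F_p$ for the discrete topology.
\end{cor}

\section{Quasi-excellent rings}

We now extend condition (*) to singular rings.

\begin{thm}\label{exist}
Every quasi-excellent ring $R$ satisfies the following condition.

\smallskip
\noindent{\rm(**)} For each finitely generated $R$-module $M$ and each $e$, every element of $F^e_*M$ has an order ideal.
\end{thm}

The proof needs three lemmas.

\begin{lem}\label{base}
Let $R\to R'$ be regular and let $x$ be an element of an $R$-module $M$. If $F^e_*x$ has order ideal $\fo$, then $F^e_*(x\otimes1)\in F^e_*(M\otimes R')$ has order ideal $\fo R'$. If $R'$ is faithfully flat and satisfies {\rm(**)}, then $R$ satisfies {\rm(**)}.
\end{lem}

\begin{proof}
The map $F^e_*M\otimes_RR'\to F^e_*(M\otimes_RR')$ is extension of scalars along the faithfully flat map of (K4). So it is a pure map of $R'$-modules, and we apply Lemma \ref{order}(b) and (c).
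\end{proof}

The next lemma adapts Fedder's computation \cite{Fe}.

\begin{lem}\label{fedder}
If $S$ satisfies {\rm(*)}, then every quotient $R=S/I$ satisfies {\rm(**)}.
\end{lem}

\begin{proof}
Let $M$ be a finitely generated $R$-module and $x\in M$. Regard $M$ as a module over $S'=S/I^{[q]}$, and let $\fc/I^{[q]}$ be the order ideal of $x$ over $S'$. We show that $I_e(\fc)R$ is the order ideal of $F^e_*x$.

Let $\Phi$ be base change along the $e$-th Frobenius of $S$; this functor is exact. An injective $R$-module $E$ equals $(0:_{\tilde E}I)$, where $\tilde E$ is its injective hull over $S$. Hence $\Phi(E)=(0:_{\Phi(\tilde E)}I^{[q]})$, which is injective over $S'$ by (K7). There is an isomorphism of groups
\[
F^e_*M\otimes_RE\cong M\otimes_{S'}\Phi(E),\qquad F^e_*x\otimes z\mapsto x\otimes(1\otimes z).
\]
The annihilator in $S$ of $1\otimes z\in\Phi(E)$ is $(\Ann_Sz)^{[q]}$. Therefore $F^e_*x\otimes z=0$ if and only if $\fc\subset(\Ann_Sz)^{[q]}$, that is, if and only if $I_e(\fc)z=0$.
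\end{proof}

The third lemma is a closure argument of L\"owenheim--Skolem type.

\begin{lem}\label{countable}
Every finite subset of a quasi-excellent ring $R$ lies in a countable quasi-excellent subring $R_0$ such that $R_0\to R$ is regular and faithfully flat.
\end{lem}

\begin{proof}
Let $R_1$ be generated by the given subset. Given a countable subring $R_i$, form a countable subring $R_{i+1}$ by adjoining the following elements.
\begin{enumerate}
\item[(i)] For all $a_1,\dots,a_n,b\in R_i$: the entries of finitely many generators of the module of $R$-linear relations on the $a_j$, and, if $b\in\sum a_jR$, the coefficients of one such expression for $b$.
\item[(ii)] For each finite subset $G$ of a polynomial ring $R_i[Y_1,\dots,Y_n]$: the coefficients of finitely many polynomials generating the nilradical of $R[Y]/(G)$, and of finitely many defining its singular locus.
\end{enumerate}
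Put $R_0=\bigcup_{i\ge1}R_i$. By (i), for every finitely generated ideal $I$ of $R_0$ the map $I\otimes_{R_0}R\to R$ is injective and $IR\cap R_0=I$. So $R$ is faithfully flat over $R_0$, and $R_0$ is Noetherian.

Let $B_0$ be of finite type over $R_0$ and put $B=B_0\otimes_{R_0}R\supset B_0$. By (ii), the nilradical of $B$ is generated by elements of $B_0$, and the singular locus of $B$ is $V(JB)$ for an ideal $J$ of $B_0$. Suppose that $B_0$ is a domain with fraction field $L$. Then $B$ is reduced and nonzero, so it is regular at some prime and $J\ne0$. Hence $L\otimes_{R_0}R$ is regular. Every finite extension of a residue field of $R_0$ occurs as such an $L$, so $R_0\to R$ is regular.

By (K6), $R_0$ is a G-ring. For arbitrary $B_0$ the map $B_0\to B$ is now regular and faithfully flat, so the singular locus of $B_0$ is the closed set $V(J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
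A finitely generated module and one of its elements are defined over a subring as in Lemma \ref{countable}. By the first part of Lemma \ref{base} we may therefore assume that $R$ is countable.

For a prime $\fp$, choose $s\notin\fp$ such that $A=R_s/\fp R_s$ is regular, and let $R^{(\fp)}$ be the $\fp$-adic completion of $R_s$. By Corollary \ref{smooth}, the identity of $A$ lifts successively to the rings $R_s/\fp^nR_s$, giving a ring map $A\to R^{(\fp)}$. Sending variables to generators of $\fp$ gives a surjection $A[[X_1,\dots,X_n]]\to R^{(\fp)}$. Its source is regular, and excellent by (K5). So $R^{(\fp)}$ satisfies (**), by Theorem \ref{regular} and Lemma \ref{fedder}.

The map $R\to R^{(\fp)}$ is regular by (K5), and its image on spectra contains $V(\fp)\setminus V(s)$. By Noetherian induction finitely many of these sets cover $\Spec R$. The product of the corresponding rings $R^{(\fp)}$ is a regular faithfully flat $R$-algebra satisfying (**). We conclude by the second part of Lemma \ref{base}.
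\end{proof}

\section{Generalized test ideals}

In this section $R$ is reduced and quasi-excellent, $\fa$ is an ideal meeting $R^\circ$, and $t\ge0$ is real. Either $\Delta=0$, or $R$ is normal and $\Delta$ is an effective $\mathbb Q$-divisor. We put $R_e=R(\up{(q-1)\Delta})\supset R$.

We use the tight closure of \cite{HY,Ta}. An element $z$ of an $R$-module $N$ lies in $0^*_N$ if there is $d\in R^\circ$ such that, for all $e\gg0$,
\[
F^e_*x\otimes z=0\text{ in }F^e_*R_e\otimes N\qquad\text{for all }x\in d\,\fa^{\up{tq}} .
\]
The (big) \emph{test ideal} is $\tau(\Delta,\fa^t)=\bigcap_N\Ann 0^*_N$, where $N$ runs through all $R$-modules. A number $t>0$ is an \emph{$F$-jumping coefficient} of $(\Delta,\fa)$ if $\tau(\Delta,\fa^s)\ne\tau(\Delta,\fa^t)$ for all $0\le s<t$.

\begin{thm}\label{test}
Write $\tau=\tau(\Delta,\fa^t)$.
\begin{enumerate}
\item[(a)] Let $b\in R^\circ$ be such that $R_b$ is regular, $\fa R_b=R_b$, and $\Delta$ vanishes on $\Spec R_b$. Then $\tau$ contains a power of $b$. In particular $\tau$ meets $R^\circ$.
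\item[(b)] $0^*_E=(0:_E\tau)$ for every injective module $E$.
\item[(c)] If $R\to R'$ is a regular map of quasi-excellent rings and $\Delta'$ is the pullback of $\Delta$, then $\tau(\Delta',(\fa R')^t)=\tau R'$. In particular $\tau$ commutes with localization and completion.
\item[(d)] $\tau(\Delta,\fa^s)=\tau$ for all $s\ge t$ sufficiently close to $t$.
\item[(e)] If $R$ is regular and $\Delta=0$, then $\tau=I_e(\fa^{\up{tq}})$ for $e\gg0$. Thus $\tau$ is the ideal $\tau(\fa^t)$ of \cite{BMS1,KLZ}.
\end{enumerate}
\end{thm}

By Theorem \ref{exist} we may define, for an ideal $J$,
\[
C_e(J)=\sum_{x\in J}\fo_{F^e_*R_e}(F^e_*x).
\]
For $z$ in an injective module, $C_e(J)z=0$ if and only if $F^e_*x\otimes z=0$ for all $x\in J$. The $x\in R$ with $F^e_*x\otimes z=0$ form an ideal, so it is enough to sum over generators of $J$. Note that $C_0(J)=J$.

\begin{lem}\label{Ce}
The operations $C_e$ commute with regular maps of quasi-excellent rings, and
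\[
C_e(I^{[q]}J)=I\,C_e(J),\qquad C_e(C_{e'}(J))\subset C_{e+e'}(J).
\]
If $R$ is regular and $\Delta=0$, then $C_e=I_e$.
\end{lem}

\begin{proof}
Regular maps preserve reducedness and normality, and pull reduced divisors back to reduced divisors. So $R_e\otimes R'=R'_e$, and the first assertion follows from Lemma \ref{base}. The displayed equality follows from $F^e_*(r^qx)\otimes z=F^e_*x\otimes rz$. If $R$ is regular and $\Delta=0$, flatness of Frobenius shows that $F^e_*x\otimes z=0$ exactly when $x\in(\Ann z)^{[q]}$, so $C_e=I_e$.

To prove the containment we may assume that $R$ is complete local. By Lemma \ref{order}(a), $C_e(J)$ is then the sum of the $\phi(F^e_*J)$ with $\phi\in\Hom(F^e_*R_e,R)$. So it suffices to show that such maps can be composed, which is clear if $\Delta=0$. In general put $D=\up{(q-1)\Delta}$ and $D'=\up{(q'-1)\Delta}$. A map $\psi:F^{e'}_*R(D')\to R$, extended to the fraction field, sends $F^{e'}_*R(D'+q'D)$ into $R(D)$, as one checks at height one primes. Since $D'+q'D\ge\up{(qq'-1)\Delta}$, the composite $\phi\circ F^e_*\psi$ is defined on $F^{e+e'}_*R_{e+e'}$.
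\end{proof}

These operations let us run the argument of Hochster and Huneke for $F$-finite rings; see \cite{Sc} for its version for pairs.

\begin{proof}[Proof of Theorem \ref{test}]
Put $T_e(J)=C_e(\fa^{\up{t(q-1)}}J)$. By Lemma \ref{Ce}, $T_e(r^qJ)=rT_e(J)$ and $T_e(T_{e'}(J))\subset T_{e+e'}(J)$. An element $b$ as in (a) exists because $R$ is reduced with closed singular locus, and $T_e=I_e$ over $R_b$. Replacing $b$ by a power, we may assume that $b\in T_1(R)$. Then $b^2\in T_e(R)$ for all $e$, since by induction
\[
T_{e+1}(R)\supset T_1(T_e(R))\supset T_1(b^p)=bT_1(R)\ni b^2 .
\]
Put $c=b^3$. Given $d\in R^\circ$, by \eqref{unit} there are $e$ and $\nu$ with $b^\nu\in T_e(d)$. For $q'\ge\nu$ we get $c\in bT_{e'}(R)=T_{e'}(b^{q'})\subset T_{e+e'}(d)$. Thus
\begin{equation}\label{uniform}
c\in T_e(d)\qquad\text{for every }d\in R^\circ\text{ and }e\gg0 .
\end{equation}

Let $J=\sum_{e\ge0}T_e(c)$ and let $z$ lie in an injective module $E$. If $Jz=0$, then $z\in0^*_E$ with multiplier $c$. Conversely, let $z\in0^*_E$ with multiplier $d$. After multiplying $d$ by an element of $\fa^{\up t}\cap R^\circ$ we have $T_e(d)z=0$ for $e\gg0$. Choose $e'$ large. By \eqref{uniform}, $T_e(c)\subset T_{e+e'}(d)$ kills $z$ for all $e\ge0$. Hence $0^*_E=(0:_EJ)$. Every module $N$ embeds in an injective $E$, and then $0^*_N\subset0^*_E$; so $J\subset\tau$. Taking $E\supset R/J$ gives the reverse containment. Therefore
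\begin{equation}\label{sum}
\tau=\sum_{e\ge0}T_e(c),
\end{equation}
and (a) and (b) follow. The same $b$ and $c$ serve for $R'$, so \eqref{sum} and Lemma \ref{Ce} give (c).

For (d), choose $c$ for the exponent $t+1$. It then serves for all smaller exponents. Let $a\in\fa\cap R^\circ$. By \eqref{uniform} and \eqref{sum}, $\tau=\sum_{e\ge0}T_e(ca)$, and the terms with $e\le n$ suffice for some $n$. If $t\le s\le t+p^{-n}$ and $e\le n$, then $a\fa^{\up{t(q-1)}}\subset\fa^{\up{s(q-1)}}$. So $\tau\subset\tau(\Delta,\fa^s)$, and the reverse containment is clear.

For (e), the ideals $J_e=I_e(\fa^{\up{tq}})$ ascend \cite[Section 2]{KLZ}. An element of an injective module $E$ killed by all of them lies in $0^*_E$, with multiplier $1$. Conversely, let $z\in0^*_E$ with multiplier $d$. For $e'\gg0$, by \eqref{unit} and Lemma \ref{Ce},
\[
J_e=I_e\bigl(I_{e'}(d\,(\fa^{\up{tq}})^{[q']})\bigr)\subset I_{e+e'}(d\,\fa^{\up{tqq'}}),
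\]
and the last ideal kills $z$. By (b), $\tau=\bigcup_eJ_e$.
\end{proof}

Taking $\Delta=0$ and $\fa=R$ gives the existence of test elements.

\begin{cor}
Let $R$ be reduced and quasi-excellent. Every $b\in R^\circ$ with $R_b$ regular has a power which is a completely stable big test element. That is, this power kills the tight closure of zero in every module over $R$, over a localization of $R$, or over a completed local ring of $R$.
\end{cor}

\section{Frobenius actions on top local cohomology}\label{S:frob}

Ideals that are not principal lead to several Frobenius actions at once, so we first extend (K8). For $F$-finite rings the dual statement is due to Blickle \cite{Bl}.

\begin{lem}\label{words}
Let $N$ be an Artinian module over a complete local ring, let $Q>1$ be a power of $p$, and let $\theta_1,\dots,\theta_r:N\to N$ be $Q$-linear. Let $N_n$ be the set of elements killed by all the words $\theta_{i_1}\cdots\theta_{i_n}$. Then the chain $N_1\subset N_2\subset\cdots$ stabilizes.
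\end{lem}

\begin{proof}
By Cohen's theorem we may assume that the ring is a power series ring $k[[x]]$ in finitely many variables. Let $k'=k(y_1,\dots,y_r)$ be a rational function field. Then $N\otimes_kk'$ is an $(x)$-power torsion module with finite-dimensional socle, hence an Artinian $k'[[x]]$-module. The formula $\theta(z\otimes\lambda)=\sum_i\theta_i(z)\otimes y_i\lambda^Q$ defines a $Q$-linear map on it, and
\[
\theta^n(z\otimes1)=\sum\theta_{i_1}\cdots\theta_{i_n}(z)\otimes y_{i_1}y_{i_2}^Q\cdots y_{i_n}^{Q^{n-1}} .
\]
Distinct words give distinct monomials, by uniqueness of base $Q$ expansions. So $N_n=\{z\mid\theta^n(z\otimes1)=0\}$, and (K8) applies.
\end{proof}

A \emph{canonical module} of $R$ is a finitely generated module $\omega$ whose completion at each maximal ideal $\fm$ is Matlis dual to $H^{\dim R_\fm}_\fm(R)$. If $R$ is Gorenstein, then $R$ itself is one. If $R$ is a normal domain, then $\omega$ is reflexive of rank one, so $\omega\cong R(K)$ for a Weil divisor $K=K_R$.

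For the rest of this section $R$ is an excellent normal domain with a canonical module, $R$ is not a field, $\fa\ne0$, and $\Delta\ge0$. We choose $K$ effective, put $\Gamma=K+\Delta$, and assume that $\bigoplus_{j\ge0}R(\lfloor-j\Gamma\rfloor)$ is a finitely generated $R$-algebra. Some Veronese subalgebra is then generated in degree one. So there is $\ell\ge1$ such that $\ell\Gamma$ is integral and the ideal $\fb=R(-\ell\Gamma)$ satisfies
\[
\fb^j=R(-j\ell\Gamma)\qquad(j\ge0).
\]
Let $m\ge1$ bound the numbers of generators of $\fa$ and $\fb$. For $i\ge0$ put
\[
\Delta_i=p^i\Gamma-K\ge0,\qquad\tau_i(t)=\tau(\Delta_i,\fa^t),\qquad u_i=p^i/\ell .
\]
Thus $\Delta_0=\Delta$. Multiplying $\Gamma$ by powers of $p$ is a device from \cite{STZ,ST}.

Fix a maximal ideal $\fm$, of height $\delta$. Let $\hat R$ be the completion of $R_\fm$, which is a normal domain, and let $F$ be the natural Frobenius action on $H=H^\delta_\fm(\hat R)$. For real $t,u\ge0$ define the submodule
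\[
Z_\fm(t,u)=\{z\in H\mid\text{for some }0\ne d\in\hat R,\ \ d\,\fa^{\up{tq}}\fb^{\up{uq}}F^e(z)=0\text{ for all }e\gg0\}.
\]
It grows with $t$.

\begin{lem}\label{dual}
We have $\tau_i(s)R_\fm=\tau_i(t)R_\fm$ if and only if $Z_\fm(s,u_i)=Z_\fm(t,u_i)$.
\end{lem}

\begin{proof}
By Theorem \ref{test}(c) we may replace $R$ by $\hat R$. For a divisor $D$ put $H(D)=H^\delta_\fm(R(D))=R(D)\otimes H$. Then $E=H(K)$ is the injective hull of the residue field, and the natural map $\pi:H\to E$ is surjective because $R(K)/R$ is torsion. By Theorem \ref{test}(b) and Matlis duality it suffices to prove that
\begin{equation}\label{preimage}
Z_\fm(t,u_i)=\pi^{-1}(0^*_E),
\end{equation}
where tight closure is taken with respect to $\Delta_i$ and $\fa^t$.

Put $D_e=\up{(q-1)\Delta_i}$ and $G_e=qK+D_e\ge0$. The map
\[
F^e_*R(D_e)\otimes R(K)\to F^e_*R(G_e),\qquad F^e_*x\otimes y\mapsto F^e_*(xy^q),
\]
is an isomorphism at primes of height at most one. So it induces an isomorphism $F^e_*R(D_e)\otimes E\cong F^e_*H(G_e)$ on top local cohomology. For $x\in R$ and $z\in H$, this takes $F^e_*x\otimes\pi(z)$ to the image of $xF^e(z)$ under $H\to H(G_e)$.

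Fix $0\ne g\in R(-K)$. For an effective divisor $G$ and $w\in H$ we claim that
\begin{equation}\label{compare}
w\mapsto0\text{ in }H(G)\ \Longrightarrow\ R(-G)w=0\ \Longrightarrow\ gw\mapsto0\text{ in }H(G).
\end{equation}
The first implication holds because multiplication by $h\in R(-G)$ on $R$ factors through $R(G)$. For the second, local duality says that every map $H(G)\to E$ is induced by some $h\in\Hom(R(G),R(K))=R(K-G)$. This map sends the image of $gw$ to $\pi((gh)w)$, which is zero because $gh\in R(-G)$.

Finally, the divisors
\[
G_e-\up{u_iq}\ell\Gamma=(D_e-q\Delta_i)+(u_iq-\up{u_iq})\ell\Gamma
\]
have bounded coefficients and are supported on a fixed divisor. Hence there is $0\ne g'\in R$ with $g'\fb^{\up{u_iq}}\subset R(-G_e)$ and $g'R(-G_e)\subset\fb^{\up{u_iq}}$ for all $e$. The factors $g$ and $g'$ can be absorbed into the multiplier $d$, so \eqref{preimage} follows from \eqref{compare}.
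\end{proof}

Part (b) of the next lemma is the usual form of Skoda's theorem (cf.\ \cite{HT}).

\begin{lem}\label{skoda}
Write $Z=Z_\fm$.
\begin{enumerate}
\item[(a)] $Z(t,u)=F^{-1}(Z(pt,pu))$.
\item[(b)] If $t\ge m$, then $Z(t+1,u)=(Z(t,u):_H\fa)$. If $u\ge m$, then $Z(t,u+1)=(Z(t,u):_H\fb)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), replace $e$ by $e+1$ in the definition. For (b), the pigeonhole principle gives $\fa^{\up{tq}+q}=\fa^{\up{tq}}\fa^{[q]}$ when $t\ge m$. Now use $F^e(az)=a^qF^e(z)$, taking a common multiplier for the finitely many generators $a$ of $\fa$. The proof for $\fb$ is the same.
\end{proof}

\section{Main results}

We keep the notation and hypotheses of Section \ref{S:frob}. Fix $i$ so large that $u=u_i$ is at least $m$ and has denominator prime to $p$. If $Q=p^\beta>1$ is such that $(Q-1)u$ is an integer, then Lemma \ref{skoda} gives, for all $\fm$ and $t$,
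\begin{equation}\label{step}
Z_\fm(t,u)=\{z\in H\mid\fb^{(Q-1)u}F^\beta(z)\subset Z_\fm(Qt,u)\}.
\end{equation}
In the next proof, the use of a descending chain of supports follows an argument of Gabber \cite{Ga}; see also \cite{Bl}.

\begin{prop}\label{left}
Let $\gamma\ge m+1$ be a rational number with denominator prime to $p$. Then $\tau_i$ is constant on an interval $[\gamma-\epsilon,\gamma)$ with $\epsilon>0$.
\end{prop}

\begin{proof}
Choose $Q=p^\beta>1$ so that $(Q-1)u$ and $(Q-1)\gamma$ are integers. Let $h_1,\dots,h_r$ generate $\fa^{(Q-1)\gamma}\fb^{(Q-1)u}$. For $n\ge0$ put $t_n=\gamma-Q^{-n}\ge m$, so that $Qt_{n+1}=t_n+(Q-1)\gamma$.

Fix $\fm$, and put $Z_n=Z_\fm(t_n,u)$ and $\theta_j=h_jF^\beta$. By \eqref{step} and Lemma \ref{skoda}(b),
\begin{equation}\label{recursion}
Z_{n+1}=\{z\in H\mid\theta_j(z)\in Z_n\text{ for all }j\}.
\end{equation}
Since $Z_0\subset Z_1$, the $\theta_j$ act on the Artinian module $H/Z_0$. By \eqref{recursion}, $Z_n/Z_0$ is the set of elements killed by all words of length $n$. So the chain $Z_n$ stabilizes, by Lemma \ref{words}.

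It remains to make this uniform in $\fm$. Let $W_n$ be the set of maximal ideals in the support of $\tau_i(t_n)/\tau_i(t_{n+1})$. It is closed in the maximal spectrum of $R$. By Lemma \ref{dual}, $\fm\notin W_n$ if and only if $Z_n=Z_{n+1}$. By \eqref{recursion} this equality implies $Z_{n+1}=Z_{n+2}$. Thus the $W_n$ descend, and by the previous paragraph their intersection is empty. The maximal spectrum is quasi-compact, so $W_n=\emptyset$ for $n\gg0$. Hence $\tau_i(t_n)$ is eventually constant, and the result follows by monotonicity.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $R$ be an excellent normal domain of characteristic $p>0$ with a canonical module, and let $\Delta$ be an effective $\mathbb Q$-divisor. Assume that the $R$-algebra
\[
\bigoplus_{j\ge0}R(\lfloor-j(K_R+\Delta)\rfloor)
\]
is finitely generated, as is the case when $K_R+\Delta$ is $\mathbb Q$-Cartier. Then for every nonzero ideal $\fa$, the $F$-jumping coefficients of $(\Delta,\fa)$ are rational and have no accumulation point in $\mathbb R$.
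\end{thm}

\begin{proof}
We may assume that $R$ is not a field. Let $\cJ_j$ be the set of $F$-jumping coefficients of $(\Delta_j,\fa)$. By Lemmas \ref{dual} and \ref{skoda}(a), the equality $\tau_{j+1}(ps)=\tau_{j+1}(pt)$ implies $\tau_j(s)=\tau_j(t)$. So $p\cJ_j\subset\cJ_{j+1}$. Hence $p^i\cJ_0\subset\cJ_i$, and it is enough to treat $\cJ_i$.

Choose $Q$ as in \eqref{step}. We check the hypotheses of Proposition \ref{criterion} for $\cJ_i$. Condition (a) follows from Theorem \ref{test}(d). By \eqref{step} and Lemma \ref{dual}, $\tau_i(Qs)=\tau_i(Qt)$ implies $\tau_i(s)=\tau_i(t)$, which gives (b). For $s,t\ge m$, Lemmas \ref{dual} and \ref{skoda}(b) show that $\tau_i(s)=\tau_i(t)$ implies $\tau_i(s+1)=\tau_i(t+1)$, which gives (c). Condition (d) follows from (a) and Proposition \ref{left}.
\end{proof}

\begin{cor}\label{mainreg}
Let $R$ be an excellent regular ring of characteristic $p>0$ and let $\fa$ be any ideal. Then $R$ satisfies condition {\rm(*)}, and the $F$-jumping coefficients of $\fa$, as defined in \cite{KLZ}, are rational and have no accumulation point in $\mathbb R$.
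\end{cor}

\begin{proof}
Condition (*) holds by Theorem \ref{regular}. The ring is a finite product of regular domains, and the set of $F$-jumping coefficients is the union of the sets for the factors. A factor on which $\fa$ vanishes contributes none. To the other factors apply Theorem \ref{test}(e) and Theorem \ref{main} with $K_R=\Delta=0$.
\end{proof}

\section{More on the excellence hypothesis}\label{S:example}

The example of this section is not needed above. It shows that excellence of $R$ cannot be weakened to excellence of its local rings. The construction is a relative form of one due to Hochster \cite{Ho}.

\begin{prop}
There is a two-dimensional regular domain $R$ whose local rings are all excellent and which does not satisfy {\rm(*)}. Moreover, for some $g\in R$ the $F$-jumping coefficients of $g$ in the local rings of $R$, taken together, accumulate at $0$.
\end{prop}

\begin{proof}
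Let $k=\mathbb F_p$ and $f_n=x_n^n+y_n^{n+1}$ for $n\ge2$. Consider the non-Noetherian ring
\[
T=k[g,x_2,y_2,x_3,y_3,\dots]/(g-f_n\mid n\ge2).
\]
It is the tensor product over $k[g]$ of the faithfully flat algebras $k[x_n,y_n]$. Let $T_N\subset T$ be the product of the factors with $n\le N$. The ring $T/gT$ is the tensor product of the geometrically integral $k$-algebras $k[x_n,y_n]/(f_n)$, so it is a domain. Also $g$ is a nonzerodivisor, and $\bigcap_ag^aT=0$ because $T$ is graded by positive rational weights. Hence $T$ is a domain. The primes $P_n=(x_n,y_n)T$ are incomparable and contain $g$, and $P_n\cap T_N=gT_N$ for $n>N$. So an element outside $gT$ lies in only finitely many $P_n$. Let $R$ be the localization of $T$ at the complement of $\bigcup P_n$.

An ideal $I\subset\bigcup P_n$ lies in some $P_n$. This is clear if $I\subset gT$. Otherwise choose $h\in I\setminus gT$. For large $N$, prime avoidance puts $I\cap T_N$ inside one of the finitely many $P_n$ containing $h$, and one of them works for infinitely many $N$. Thus the maximal ideals of $R$ are the $P_nR$.

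Fix $n$ and define $T'$ and $T'_N$ by omitting the $n$-th factor. Then $V=T'_{(g)}$ is a discrete valuation ring. It is the union of the discrete valuation rings $V_N=(T'_N)_{(g)}$, which have the same uniformizer $g$, and its residue field is separable over theirs. The module $\Omega_{V_N}$ is free of finite rank, so by \eqref{conormal} and Lemma \ref{flat}(b) the map $\Omega_{V_N}\otimes\hat V\to\Omega_{\hat V}$ is injective. Hence $\Frac\hat V$ is separable over each $\Frac V_N$ \cite[Theorem 26.6]{Ma}, and so over $\Frac V$. Therefore $V$ is excellent. The local ring $T_{P_n}$ is the localization of $V[x_n,y_n]/(g-f_n)$ at $(x_n,y_n)$, so it is excellent and regular of dimension two.

Every nonzero ideal of $R$ has the form $g^aI$ with $I\not\subset gR$. Such an $I$ is finitely generated at each maximal ideal and contains an element lying in only finitely many of them, so it is finitely generated. Thus $R$ is Noetherian and regular.

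Finally, $g=f_n\in P_n^{[q]}$ whenever $n\ge q$. So \eqref{unit} cannot hold for $d=g$, and (*) fails. In $T_{P_n}$ with $n\ge q$, the ideal $\tau(g^{1/q})=I_e(g)$ is proper while $\tau(g^0)$ is the unit ideal. By Theorem \ref{test}(d), $g$ has an $F$-jumping coefficient in $(0,1/q]$ in this ring.
\end{proof}

\end{document}
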